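# Ground states of the two-dimensional dipolar Ising model at every coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the zero-temperature phase diagram of the square-lattice Ising model with nearest neighbor coupling $J$ and antiferromagnetic dipolar interaction $|x-y|^{-3}$, for all real $J$. As $J$ increases, the ground state passes from the Néel state through an infinite sequence of checkerboards with $1\times n$ tiles, accumulating at $J\approx0.4403$, and then through periodic stripes of widths $1,2,3,\dots$ There are no other periodic ground states, even at the transition points. In particular, the stripe conjecture for this model holds, with the optimal threshold in $J$. The proof uses no small parameter. It rests on Fourier bounds that are sharp for two consecutive stripe widths at once.

## 1. Introduction and main results

Short range attraction and long range repulsion often combine to produce periodic patterns. The standard example is an ultrathin magnetic film with out-of-plane magnetization, modeled by an Ising ferromagnet with dipolar interactions [DMW]. Its ground states have been predicted by comparing the energies of candidate patterns. MacIsaac et al. [MWRD] found stripes whose width grows with the exchange coupling. Rastelli, Regina and Tassi [RRT] found that infinitely many rectangular checkerboards intervene between the Néel state and the stripes.

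The rigorous theory is based mainly on reflection positivity. This method gives the Néel state when there is no ferromagnetic coupling [FILS], and it identifies the minimizers among quasi-one-dimensional configurations [GLL06, GLL07]. For a repulsion $|x-y|^{-p}$ with $p>2d$, Giuliani and Seiringer [GS], building on [GLS], proved that stripes are exact ground states near the ferromagnetic transition, where they are very wide. Work on related functionals [GR, DR, K] lowered the exponent to $p\ge d+2-\epsilon$, again for very wide stripes. For the dipolar case $d=2$, $p=3$, Fermi and Giuliani [FG] formulated the conjecture that the minimizers are striped for large $J$, and proved it among configurations whose domain walls are straight lines.

Here we solve the dipolar ground state problem for every value of the coupling. This includes the narrow stripes studied in simulations and the phases that are not striped.

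The formal Hamiltonian is
$$
H(\sigma)=-J\sum_{\langle x,y\rangle}(\sigma_x\sigma_y-1)+\sum_{\{x,y\}}\frac{\sigma_x\sigma_y-1}{|x-y|^3},\qquad \sigma\in\{\pm1\}^{\mathbb Z^2},\quad J\in\mathbb R. \tag{1.1}
$$
The sums run over nearest neighbor pairs and over all pairs of distinct sites, respectively. We call $\sigma$ *periodic* if it has some period $L$ in both coordinate directions, and we write $e_J(\sigma)$ for its energy per site.

Let $[m,n]$ be the set of translations, rotations and spin flips of the checkerboard $(-1)^{\lfloor x_1/m\rfloor+\lfloor x_2/n\rfloor}$. Let $[h,\infty]$ be the analogous set for the stripes $(-1)^{\lfloor x_1/h\rfloor}$. Thus $[1,1]$ consists of the two Néel states. We denote by $I_n$ the coupling at which $[1,n]$ and $[1,n+1]$ have equal energy, and by $J_h$ the coupling at which $[h,\infty]$ and $[h+1,\infty]$ do. Explicit formulas are given in Lemma 2. We shall see that
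$$
-\infty=:I_0<I_1<I_2<\dots\nearrow I_\infty<J_1<J_2<\dots\nearrow\infty .
$$
Define
$$
\mathcal G(J)=\begin{cases}[1,n]& \text{if } I_{n-1}<J<I_n,\quad n\ge1,\\ [1,\infty]&\text{if } I_\infty\le J<J_1,\\ [h,\infty]&\text{if } J_{h-1}<J<J_h,\quad h\ge2,\end{cases}
$$
and at the transition points set $\mathcal G(I_n)=[1,n]\cup[1,n+1]$ and $\mathcal G(J_h)=[h,\infty]\cup[h+1,\infty]$. Let $e_0(J)$ be the common energy per site of the elements of $\mathcal G(J)$.

**Theorem 1.** *For every $J\in\mathbb R$ and every periodic $\sigma$ we have $e_J(\sigma)\ge e_0(J)$, with equality if and only if $\sigma\in\mathcal G(J)$.*

Numerically, $I_1\approx0.4152$, $I_\infty\approx0.4403$, $J_1\approx1.2585$ and $J_2\approx2.1724$ [RRT, FRA]. These values are not used below. Theorem 1 identifies the minimizers on every torus that accommodates an element of $\mathcal G(J)$. It therefore proves the conjecture of [FG] for all $J\ge I_\infty$, and shows that its conclusion fails for all $J<I_\infty$.

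As in [GS], an *infinite volume ground state* is a configuration whose energy cannot be lowered by changing finitely many spins.

**Theorem 2.** *For every $J\in\mathbb R$, the periodic infinite volume ground states are exactly the elements of $\mathcal G(J)$. Any nontrivial change of finitely many spins in one of them raises the energy by at least $1/50$.*

Both theorems follow from a lower bound that charges a fixed amount of energy to each local defect.

### 1.1 Corners and unbalanced plaquettes

To the plaquette with lower left site $x$ we attach the numbers
$$
Q_x^\pm=\sigma_x\pm\sigma_{x+e_1}\pm\sigma_{x+e_2}+\sigma_{x+e_1+e_2}\in\{0,\pm2,\pm4\}.
$$
The plaquette is a *corner* if $Q_x^-\ne0$, and it is *unbalanced* if $Q^+_x\neq0$. For periodic $\sigma$, let $d^-(\sigma)$ and $d^+(\sigma)$ be the densities of these two kinds of defects.

If a rectangle contains no corner, then $\sigma_x=a(x_1)+b(x_2)$ on it. Since $\sigma$ takes only two values, one of $a,b$ is constant, so $\sigma$ depends on a single coordinate there. Applying this to $(-1)^{x_1+x_2}\sigma_x$, we see that a configuration without unbalanced plaquettes has the form $(-1)^{x_2}\eta_{x_1}$, up to a rotation.

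Let $\lambda=\lambda(J)$ equal $0$ for $J\le I_\infty$, equal $1$ for $J\ge J_1$, and be affine in between.

**Theorem 3.** *For every $J\in\mathbb R$ and every periodic $\sigma$,*
$$
e_J(\sigma)\ge e_0(J)+\frac1{50}\Big(\lambda\, d^-(\sigma)+(1-\lambda)\,d^+(\sigma)\Big). \tag{1.2}
$$

To deduce Theorem 1, suppose that $e_J(\sigma)=e_0(J)$. Up to a rotation, (1.2) forces $\sigma_x=\eta_{x_1}$ if $J\ge J_1$, and $\sigma_x=(-1)^{x_2}\eta_{x_1}$ if $J\le I_\infty$. In both cases $\eta$ is identified by Lemma 2 below. For intermediate $J$ both densities vanish, and hence $\sigma\in[1,\infty]$.

To deduce Theorem 2, let $\sigma\neq\sigma^*\in\mathcal G(J)$ differ from $\sigma^*$ on a finite set. Repeat the perturbation with a large period $L$ that is a multiple of the period of $\sigma^*$. Apply (1.2), multiply by $L^2$, and let $L\to\infty$. The interaction is summable, so
$$
H(\sigma)-H(\sigma^*)\ge\tfrac1{50}\big(\lambda N^-+(1-\lambda)N^+\big),
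$$
where $N^\pm$ count the defects of $\sigma$. The plaquette attached to the lexicographically last flipped site contains exactly one flipped spin. It is thus a defect of both kinds, and the right side is at least $1/50$.

Conversely, let $\sigma\notin\mathcal G(J)$ be periodic. Replacing it by $\sigma^*$ in a square of side $L$ changes the energy by $L^2(e_0(J)-e_J(\sigma))+O(L\log L)$. By Theorem 1, this is negative for large $L$.

**Remark (method).** Our proof is a linear programming bound in the tradition of [CE, CK]. The closest precedent is the work of Reggiani [R] on continuum Ohta–Kawasaki and Yukawa energies. There, a compactly supported Fourier minorant, sharp for stripes of one given width, is lifted radially and combined with a translation inequality. On the lattice the width jumps, and at a jump the bound has to be sharp for two widths. We achieve this by adding the fact that a sum of an odd number of spins cannot vanish, which gives the hypermetric inequalities of [DL]. The radial lift is replaced by a construction in $SU(2)$. The splitting into rows, columns and a positive cross term is in the spirit of [GR, DR].

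**Remark (scope).** We do not treat positive temperatures, external fields or other exponents. The numerical input consists of a few evaluations of elementary functions, collected in Appendix A.

## 2. Proof of Theorem 3

We first solve the one-dimensional problems, in a form that can be extended to two dimensions. We then prove (1.2) at the points $J_h$ and for $J\le I_\infty$. The remaining couplings follow by interpolation.

### 2.1 Fourier representation

The spectral measure $\mu$ of a periodic $\sigma$ is the probability measure on $(-\pi,\pi]^2$ for which $\int e^{ik\cdot z}d\mu$ is the average of $\sigma_x\sigma_{x+z}$ over $x$. Put
$$
V(k)=\sum_{z\ne0}\frac{\cos(k\cdot z)}{|z|^3},\qquad t(k)=2-2\cos k,\qquad t_i=t(k_i),\qquad s_i=\cos^2\frac{k_i}2=1-\frac{t_i}4,
$$
and $T=t_1+t_2$, $P=t_1t_2$. Then
$$
\mathcal E_J(\sigma):=2e_J(\sigma)+V(0)=\int\big(V+JT\big)\,d\mu. \tag{2.1}
$$
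The averages of $(Q_x^-)^2$ and $(Q^+_x)^2$ are $\int P\,d\mu$ and $16\int s_1s_2\,d\mu$. Consequently
$$
\int P\,d\mu\ge4d^-,\qquad \int s_1s_2\,d\mu\ge\tfrac14d^+. \tag{2.2}
$$

Let $B(x)=xK_1(x)$, where $K_1$ is the modified Bessel function and $B(0)=1$. Poisson summation and the formula $K_1(x)=x\int_1^\infty e^{-xu}\sqrt{u^2-1}\,du$ give, for $r\ge1$,
$$
v_\kappa(r):=\sum_{y\in\mathbb Z}\frac{\cos\kappa y}{(r^2+y^2)^{3/2}}=\frac2{r^2}\sum_{j\in\mathbb Z}B(|\kappa+2\pi j|r)=\int_0^\infty\varrho_\kappa(\alpha)e^{-\alpha r}d\alpha, \tag{2.3}
$$
where $\varrho_\kappa(\alpha)=2\sum_j(\alpha^2-(\kappa+2\pi j)^2)_+^{1/2}$. Comparing the sum with an integral, we find
$$
2\alpha\le\varrho_0(\alpha)\le2\alpha+\tfrac12\alpha^2\,\mathbf 1_{\alpha>2\pi}. \tag{2.4}
$$
With
$$
p_\alpha(k)=\sum_{r\in\mathbb Z}e^{-\alpha|r|+irk}=\frac{\sinh\alpha}{\cosh\alpha-\cos k},
$$
we obtain
$$
F_\kappa(k):=V(k,\kappa)=\text{const}+\int_0^\infty\varrho_\kappa(\alpha)\,(p_\alpha(k)-1)\,d\alpha. \tag{2.5}
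$$
We write $F=F_0$. The part $2\alpha$ of $\varrho_0$ contributes $(\pi-k)^2+\text{const}$ to $F$ on $[0,\pi]$. The remaining part is decreasing in $k$. Hence, regarding $F$ as a function of $t=t(k)$,
$$
-\frac{dF}{dt}\ge\frac{\pi-k}{\sin k}\quad(0<k<\pi),\qquad F(\pi/2)-F(\pi)\ge\frac{\pi^2}4. \tag{2.6}
$$

### 2.2 The one-dimensional problems

Fix $\kappa\in\{0,\pi\}$ and $h\ge1$. For $1\le j\le h$ let
$$
W_j=\{0,\dots,j\}\cup\{h+1,\dots,h+j\},\qquad X_j(k)=\sum_{r\in W_j}e^{irk}.
$$
Each $W_j$ has an odd number of elements. For $\alpha>0$ define
$$
Z=\cosh\big((h+\tfrac12)\alpha\big)+\cosh\tfrac\alpha2=2\cosh\tfrac{h\alpha}2\cosh\tfrac{(h+1)\alpha}2,
$$
$$
\zeta(i)=\tfrac12\sinh\big(\alpha(h-i)_+\big),\qquad \delta_j=\zeta(j-1)-2\zeta(j)+\zeta(j+1)\ge0 .
$$
For $1\le r,j\le h$ set
$$
b_r=\int_0^\infty\varrho_\kappa\,\frac{\sinh((h+\frac12-r)\alpha)}{Z}\,d\alpha,\qquad \beta_j=\int_0^\infty\varrho_\kappa\,\frac{\delta_j}{Z^2}\,d\alpha,
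$$
$$
N(k)=\sum_{j=1}^h\beta_j\big(|X_j(k)|^2-1\big),\qquad R(k)=4\cos^2\tfrac{hk}2\,\cos^2\tfrac{(h+1)k}2\int_0^\infty\varrho_\kappa\,\frac{p_\alpha(k)}{Z^2}\,d\alpha .
$$
The dependence on $h$ and $\kappa$ is suppressed. With $q=e^{-\alpha}$ we have
$$
\frac{\sinh((h+\frac12-r)\alpha)}{Z}=\frac{q^r-q^{2h+1-r}}{\Pi},\qquad \Pi=(1+q^h)(1+q^{h+1}). \tag{2.7}
$$

**Lemma 1.** *There is a constant $m=m(h,\kappa)$ such that*
$$
F_\kappa(k)=m-\sum_{r=1}^hb_r\,t(rk)+N(k)+R(k). \tag{2.8}
$$

*Proof.* By (2.5), it suffices to compare the Fourier coefficients of order $r\ge1$ at fixed $\alpha$. Write $\operatorname{sh}(i)=\sinh(\alpha i_+)$. We use
$$
4\cos^2\tfrac{hk}2\cos^2\tfrac{(h+1)k}2=1+\cos hk+\cos(h+1)k+\tfrac12\cos(2h+1)k+\tfrac12\cos k,
$$
its hyperbolic analogue for $Z^2$, and
$$
p_\alpha(k)(\cosh j\alpha-\cos jk)=\sum_r\operatorname{sh}(j-|r|)e^{irk}.
$$
These identities show that the $r$-th coefficient of $p_\alpha\cdot\big(Z^2-4\cos^2\frac{hk}2\cos^2\frac{(h+1)k}2\big)$ is
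$$
\operatorname{sh}(h-r)+\operatorname{sh}(h+1-r)+\tfrac12\operatorname{sh}(2h+1-r). \tag{2.9}
$$

The $r$-th coefficient of $|X_j|^2$ counts the pairs in $W_j$ at distance $r$. It equals $(j+h+1-r)_+$ if $r>h$, and $(j-r)_++(j+1-r)_++(j-h+r)_+$ if $r\le h$. Moreover, $\sum_{j=1}^h(j-i)_+\delta_j=\zeta(i)$ for $i\ge0$.

For $r>h$, the coefficient of $\sum_j\delta_j|X_j|^2$ is therefore $\zeta(r-h-1)$, which equals (2.9). For $r\le h$ it is $\zeta(r)+\zeta(r-1)+\zeta(h-r)$, which falls short of (2.9) by
$$
\tfrac12\big[\operatorname{sh}(h-r)+\operatorname{sh}(h+1-r)+\operatorname{sh}(2h+1-r)-\operatorname{sh}(r)\big]=Z\sinh\big((h+\tfrac12-r)\alpha\big).
$$
Dividing by $Z^2$ and integrating against $\varrho_\kappa$ gives (2.8). ∎

For a periodic sequence $\eta\in\{\pm1\}^{\mathbb Z}$ with spectral measure $\nu$, let
$$
E^\kappa_J(\eta)=\int(F_\kappa+Jt)\,d\nu .
$$
The configuration $\eta_{x_1}$ has $\mathcal E_J=E_J^0(\eta)$. The configuration $(-1)^{x_2}\eta_{x_1}$ has $\mathcal E_J=E^\pi_J(\eta)+4J$.

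A *block* of $\eta$ is a maximal interval of equal spins. An *$h$-wave* is a sequence all of whose blocks have length $h$. The minimizers of such one-dimensional energies were found in [GLL06] by reflection positivity. We obtain them from (2.8).

**Lemma 2.** *Let $J^\kappa_h=\sum_{r=1}^hr\,b_r$ and $J_0^\kappa=-\infty$. The numbers $J_h^\kappa$ increase strictly to $\sum_{r\ge1}r\,v_\kappa(r)$. The minimizers of $E^\kappa_J$ among periodic sequences are:*

1. *the $h$-waves, if $J^\kappa_{h-1}<J<J^\kappa_h$;*
2. *the $h$-waves and the $(h+1)$-waves, if $J=J_h^\kappa$, in which case the minimum is $m$;*
3. *the constant sequences, if $\kappa=\pi$ and $J=\sum_r r\,v_\pi(r)$.*

*In particular, $J_h=J_h^0$, $I_n=J_n^\pi$ and $I_\infty=\sum_rr\,v_\pi(r)$.*

*Proof.* The expression (2.7) increases strictly to $q^r$ as $h\to\infty$. This proves the first claim.

If $\eta_x\ne\eta_{x+r}$, then at least one of the $r$ intervening bonds joins opposite spins. Hence
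$$
\int\big(r\,t(k)-t(rk)\big)\,d\nu\ge0, \tag{2.10}
$$
with equality if and only if all blocks have length at least $r$. Also $\int N\,d\nu\ge0$, because $\sum_{r\in W_j}\eta_{x+r}$ is odd. Since $R\ge0$, Lemma 1 gives $E^\kappa_J\ge m$ at $J=J_h^\kappa$.

For $h$-waves and $(h+1)$-waves, all terms but one of the sum over $W_j$ cancel in pairs, and $R$ vanishes on the support of $\nu$. These sequences thus attain $m$.

Conversely, equality implies that all blocks have length at least $h$. It also implies $\int R\,d\nu=0$, that is,
$$
\eta_x+\eta_{x+h}+\eta_{x+h+1}+\eta_{x+2h+1}=0\quad\text{for all }x.
$$
In particular $\eta$ is not constant. Let a block start at $x+1$. If it is longer than $h$, the relation at $x+1$ shows that its length is $h+1$. If its length is $h$, the relation at $x$ shows that the next block also has length $h$. By periodicity, all blocks have the same length. This proves item 2.

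Item 1 follows for $h\ge2$ because $E^\kappa_J$ is affine in $J$. For $h=1$ we use in addition that $\int t\,d\nu$ is maximal exactly for the $1$-waves. Item 3 follows from (2.10) and the identity
$$
F_\pi(k)-F_\pi(0)+I_\infty t(k)=\sum_rv_\pi(r)\big(r\,t(k)-t(rk)\big).\qquad∎
$$

Since $v_0(r)\ge2/r^2$, we have $J_h\to\infty$. Evaluating (2.8) for $h=1$ at $k=\pi/2$ and $k=\pi$, and using (2.6), gives
$$
J_1=\tfrac12\big(F(\pi/2)-F(\pi)\big)\ge\pi^2/8. \tag{2.11}
$$
On the other hand, $I_\infty<0.46$ by (A.1) below. This establishes the ordering stated in the introduction.

### 2.3 From one dimension to two

For $k\in[-\pi,\pi]^2$ define $\omega=\omega(k)\in[0,\pi]$ by
$$
\cos\frac\omega2=\cos\frac{k_1}2\cos\frac{k_2}2,
$$
and put $s=\cos^2\frac\omega2=s_1s_2$ and $\Lambda=t(\omega)=T-P/4$. On the coordinate axes, $\omega=|k|$. From $s_1+s_2\ge2\sqrt s$ we get
$$
T\le8(1-\sqrt s)\le\omega^2,\qquad P\le\frac{T^2}4\le\min\Big\{\frac{\omega^4}4,\ \frac{\Lambda^2}{(1+\sqrt s)^2}\Big\}. \tag{2.12}
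$$
Terms of the form $A(\omega)P$ below are understood to vanish at $k=0$.

The first lemma compares $V$ with its values on the axes and on the boundary of the Brillouin zone.

**Lemma 3.** *(a) There is a function $A(\omega)$ on $(0,\pi]$, convex as a function of $s$, such that*
$$
V(k)\ge F(\omega)-A(\omega)P. \tag{2.13}
$$
*It satisfies*
$$
A(\pi)\le0.115,\qquad \Lambda A(\omega)\le0.27\ \text{ for }\omega\le\tfrac\pi3,\qquad \omega^2A(\omega)\le0.17\ \text{ for }\omega\le\tfrac12. \tag{2.14}
$$
*(b) We have $V(k)\ge F_\pi(k_1)+F_\pi(k_2)-F_\pi(\pi)+1.2\,s_1s_2$.*

*Proof.* Write $|z|^{-3}=\frac2{\sqrt\pi}\int_0^\infty\sqrt u\,e^{-u|z|^2}du$. Jacobi's triple product formula, with $w=e^{-u}$, reads
$$
\sum_{n\in\mathbb Z}w^{n^2}e^{ink}=\prod_{l\ge1}(1-w^{2l})\Big((1-w^{2l-1})^2+4w^{2l-1}\cos^2\frac k2\Big).
$$
This is a power series $\sum_a\theta_a(u)\cos^{2a}\frac k2$ with nonnegative coefficients. By Tonelli's theorem,
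$$
V(k)=V(\pi,\pi)+\sum_{(a,b)\ne(0,0)}c_{ab}\,s_1^as_2^b,\qquad c_{ab}=\frac2{\sqrt\pi}\int_0^\infty\sqrt u\,\theta_a\theta_b\,du\ge0, \tag{2.15}
$$
and $\sum c_{ab}<\infty$.

For (a), let $S_{ab}(x)=x^a+\dots+x^{b-1}$. Since $c_{ab}=c_{ba}$,
$$
F(\omega)-V(k)=\sum_{a<b}c_{ab}(s_1^a-s_1^b)(s_2^a-s_2^b)=\frac P{16}\sum_{a<b}c_{ab}S_{ab}(s_1)S_{ab}(s_2). \tag{2.16}
$$
Chebyshev's sum inequality gives $S_{ab}(s_1)S_{ab}(s_2)\le(b-a)S_{ab}(s)$. So (2.13) holds with
$$
A=\frac1{16}\sum_{a<b}c_{ab}(b-a)S_{ab}(s),
$$
which is convex in $s$.

To compute $A$, fix $k_1\in(0,\pi]$, divide (2.16) by $t_2$, and let $k_2\to0$. We have $F(k_1)-V(k)=\sum_{y\ge1}v_{k_1}(y)\,t(yk_2)$ and $\Lambda-t_1=s_1t_2$. Monotone convergence then yields
$$
t(\omega)A(\omega)=\sum_{y\ge1}y^2v_\omega(y)+\cos^2\frac\omega2\ \frac{dF}{dt}(\omega). \tag{2.17}
$$
The bounds (2.14) are derived from this formula in Appendix A.1.

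For (b), (2.15) gives the stated inequality with $c_{11}$ in place of $1.2$. Expanding around $k=\pi$, we find $\theta_1=4\sum_{n\ge1}(-1)^{n-1}n^2w^{n^2}$. For $u\ge3/4$ this is at least $4(w-4w^4)>0$. Hence
$$
c_{11}\ge\frac{16\sqrt3}{\sqrt\pi}\Big(\frac12e^{-3/2}-\frac85e^{-15/4}+2e^{-6}\Big)>1.2.\qquad∎
$$

The next lemma shows how the positivity properties used in Lemma 2 behave under the substitution $k\to\omega$. Let $D_j(k)=\sum_{|r|\le j}e^{irk}$, and define
$$
C_j(k)=D_j(0)-D_j(k_1)-D_j(k_2)+D_j(\omega)=\sum_{r=1}^j\big(t(rk_1)+t(rk_2)-t(r\omega)\big).
$$

**Lemma 4.** *(a) Let $W\subset\{0,\dots,\ell\}$ have odd cardinality. For every periodic $\sigma$,*
$$
\int\Big(\Big|\sum_{r\in W}e^{ir\omega}\Big|^2-1+\frac{\ell^2}4P\Big)\,d\mu\ge0.
$$
*(b) We have $C_j\ge0$, $C_1=P/4$ and $C_2\ge(\frac14+3s)P$. If $j\omega\le2$, then*
$$
C_j\ge\frac{(2j+1)j^2(j+1)^2}{90}\,P .
$$

*Proof.* Let $\tau_1,\tau_3$ be Pauli matrices, and set
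$$
U(k)=e^{ik_1\tau_3/2}e^{ik_2\tau_1/2}\in SU(2).
$$
Its trace is $2\cos\frac\omega2$, so its eigenvalues are $e^{\pm i\omega/2}$.

(a) Consider
$$
M(k)=e^{i\ell(k_1+k_2)/2}\sum_{r\in W}U(k)^{2r-\ell}.
$$
This is a trigonometric polynomial with frequencies in $\{0,\dots,\ell\}^2$. The matrix $M(k)$ is normal, and both its eigenvalues have modulus $|\sum_{r\in W}e^{ir\omega}|$.

Fix a unit vector $\xi\in\mathbb C^2$, write $M(k)\xi=\sum_zm_ze^{ik\cdot z}$, and put $Y_x=\sum_zm_z\sigma_{x+z}$. By Parseval's identity, the average of $|Y_x|^2$ is $\int|\sum_{r\in W}e^{ir\omega}|^2d\mu$.

Suppose that the box $x+\{0,\dots,\ell\}^2$ contains no corner. Then $\sigma_{x+z}$ depends on one coordinate there, say $\sigma_{x+z}=\eta_{z_1}$. In this case $Y_x$ is determined by $M(k_1,0)$, and
$$
Y_x=\Big(\sum_{r\in W}\eta_r\Big)\xi_++\Big(\sum_{r\in W}\eta_{\ell-r}\Big)\xi_-,
$$
where $\xi_\pm$ are the projections of $\xi$ on the eigenspaces of $\tau_3$. Both sums are odd, so $|Y_x|^2\ge1$. If $\sigma$ depends on the second coordinate, the same argument applies with $\tau_1$.

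Thus, for every $x$, we have $|Y_x|^2+\frac14\sum(Q^-)^2\ge1$, where the sum is over the $\ell^2$ plaquettes of the box. Averaging over $x$ proves (a).

(b) The trace of $U(k)$ in the spin $j$ representation is $D_j(\omega)$. Computing it in the eigenbases of the two generators gives
$$
D_j(\omega)=\sum_{|z_1|,|z_2|\le j}w_z\,e^{ik\cdot z},
$$
where the $w_z\ge0$ are the squared overlaps of the eigenvectors. The left side is even in each $k_i$. It follows that
$$
C_j=\frac14\sum_zw_z\,t(z_1k_1)\,t(z_2k_2)\ge0. \tag{2.18}
$$

In terms of $s$ we have $D_1=4s-1$ and $D_2=16s^2-12s+1$. Therefore $C_1=P/4$ and $C_2=\big((1+s_1)(1+s_2)-\frac34\big)P\ge(\frac14+3s)P$.

For an integer $n\geq1$, the inequality $1-\cos rk\le r^2t(k)/2$ gives
$$
\frac{t(nk)}{t(k)}=\sum_{|r|<n}(n-|r|)\cos rk\ge n^2\Big(1-\frac{n^2t(k)}{12}\Big).
$$
If $j\omega\le2$, then $j^2T\le4$ by (2.12). Hence (2.18) yields $C_j\ge\frac23M_jP$, where $M_j=\frac14\sum_zw_zz_1^2z_2^2$ is the coefficient of $t_1t_2$ in $D_j(\omega)$. Inserting $\Lambda=t_1+t_2-t_1t_2/4$ in the expansion
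$$
D_j(\omega)=(2j+1)\Big(1-\frac{j(j+1)}6\Lambda+\frac{(j-1)j(j+1)(j+2)}{120}\Lambda^2-\dots\Big),
$$
we find
$$
M_j=\frac{(2j+1)j(j+1)(2j^2+2j+1)}{120}\ge\frac{(2j+1)j^2(j+1)^2}{60}.\qquad∎
$$

### 2.4 The transition points $J_h$ with $h\ge2$

In this subsection and the next, $\kappa=0$. Put $b_{h+1}=0$ and
$$
a_j=b_j-b_{j+1},\qquad \gamma=\frac14\sum_{j=1}^h\beta_j(h+j)^2 .
$$
The following bounds are proved in Appendix A.2.

**Lemma 5.** *(a) For $h\ge2$,*
$$
a_j\ge\frac{3(2j+1)}{2j^2(j+1)^2}\quad(1\le j\le h),\qquad a_1+a_2\ge1.62,\qquad\gamma\le0.28,
$$
*and $R(\omega)\ge0.032\,\omega$ for $\omega\le2/(h+1)$.*

*(b) For $h=1$, we have $\beta_1\le0.206$, and $R(\omega)\ge0.09$ for $\omega\le\pi/3$.*

Let $h\ge2$. Insert (2.8), evaluated at $\omega$, into (2.13), and recall that $J_h=\sum_r rb_r$. A summation by parts gives
$$
V+J_hT\ \ge\ m+\sum_{i=1,2}\sum_{r=1}^hb_r\big(r\,t(k_i)-t(rk_i)\big)+\big(N(\omega)+\gamma P\big)+\Delta, \tag{2.19}
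$$
where
$$
\Delta=\sum_{j=1}^ha_jC_j+R(\omega)-\big(A(\omega)+\gamma\big)P .
$$
The double sum in (2.19) has nonnegative $\mu$-integral, by (2.10) applied to the rows and columns of $\sigma$. So does $N(\omega)+\gamma P$, by Lemma 4(a) with $W=W_j$ and $\ell=h+j$. We claim that
$$
\Delta\ge P/100\quad\text{for all }k. \tag{2.20}
$$

All the terms $a_jC_j$ and $R$ are nonnegative. Since $a_2\ge5/24$, Lemmas 4(b) and 5(a) give
$$
a_1C_1+a_2C_2-\gamma P\ge(0.125+0.625\,s)P. \tag{2.21}
$$
We may assume $k\neq0$, and we distinguish three cases.

*Case 1: $\omega\ge1/2$.* By (2.14), $A(\pi)\le0.115$ and $A(1/2)\le0.68$. Convexity in $s$ and $\cos^2\frac14>0.938$ imply $A\le0.115+0.61\,s$. Now (2.20) follows from (2.21).

*Case 2: $2/(h+1)<\omega<1/2$.* The integer $j=\lfloor2/\omega\rfloor$ satisfies $4\le j\le h$. Lemmas 4(b) and 5(a) give $a_jC_j\ge(2j+1)^2P/60$. On the other hand,
$$
A\le\frac{0.17}{\omega^2}\le0.0425\,(j+1)^2\le\frac{(2j+1)^2}{60}.
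$$
So $a_jC_j\ge AP$, and (2.21) again gives (2.20).

*Case 3: $\omega\le2/(h+1)$ and $\omega<1/2$.* By (2.12), (2.14) and Lemma 5(a),
$$
AP\le0.0425\,\omega^2\le0.032\,\omega\le R(\omega),
$$
and we conclude in the same way.

Integrating (2.19), we obtain
$$
\mathcal E_{J_h}(\sigma)\ge m+\frac1{100}\int P\,d\mu. \tag{2.22}
$$

### 2.5 The transition point $J_1$

For $h=1$ we have $J_1=b_1$ and $N(\omega)=\beta_1(\Lambda-2)(\Lambda-4)$. Here we replace Lemma 4(a) by a more economical parity inequality.

The sum of the four neighbors of a spin minus the spin itself is odd. Hence
$$
N'=(3-T)^2-1
$$
has nonnegative $\mu$-integral. The sum of the spins at $x$, $x+(1,2)$ and $x+(2,1)$ is odd as well. Averaging over this triple and its mirror image shows that
$$
N''=2+2\big(\cos k_1\cos2k_2+\cos2k_1\cos k_2+\cos k_1\cos k_2\big)=N'+\tfrac12(5-T)P
$$
also has nonnegative integral. Since $T=\Lambda+P/4$,
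$$
\tfrac12(N'+N'')=(\Lambda-2)(\Lambda-4)+\tfrac14(\Lambda-1)P.
$$
Combining this with (2.8) and (2.13) gives
$$
V+J_1T\ge m+\frac{\beta_1}2(N'+N'')+R(\omega)+\Big(\frac{J_1}4-\frac{\beta_1}4(\Lambda-1)-A(\omega)\Big)P. \tag{2.23}
$$

The last bracket is concave in $\Lambda=4(1-s)$. By (2.11), (2.14) and Lemma 5(b), it is at least $0.308-0.27$ at $\Lambda=1$, and at least $0.308-0.155-0.115$ at $\Lambda=4$. It therefore exceeds $1/100$ for $1\le\Lambda\le4$.

For $\Lambda\le1$, that is, $\omega\le\pi/3$, (2.12) gives $P\le\Lambda^2/3$. Hence $AP\le0.09\le R(\omega)$, while the rest of the bracket is at least $0.308$.

Integrating (2.23), we conclude that (2.22) holds for $h=1$ as well.

### 2.6 The range $J\le I_\infty$

Here we compare the energy with that of the diagonals of $\sigma$. Write
$$
f(k)=F_\pi(k)+Jt(k)=\text{const}+2\sum_{r\ge1}\tilde v_r\cos rk,
$$
where $\tilde v_1=v_\pi(1)-J$ and $\tilde v_r=v_\pi(r)$ for $r\ge2$. Let
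$$
\bar f(k)=\tfrac12\big(f(k_1+k_2+\pi)+f(k_1-k_2+\pi)\big).
$$
The integral $\int\bar f\,d\mu$ is the average of $E^\pi_J$ over the periodic sequences $n\mapsto(-1)^n\sigma_{x+n(1,\pm1)}$. In particular,
$$
\int\bar f\,d\mu\ge\min E_J^\pi. \tag{2.24}
$$

Set $u_{i,r}=1-\cos r(k_i-\pi)$. Then $u_{i,1}=2s_i$ and $0\le u_{i,r}\le2r^2s_i$. Using $J\le I_\infty=\sum_rr\,v_\pi(r)$ for the term $r=1$, we obtain
$$
\begin{aligned}
\bar f(k)-f(k_1)-f(k_2)+f(\pi)&=2\sum_{r\ge1}(-1)^r\tilde v_r\,u_{1,r}u_{2,r}\\
&\le8s_1s_2\sum_{r\ge2}(r+r^4)v_\pi(r)\le1.04\,s_1s_2 .
\end{aligned}
$$
The last step is (A.2). Lemma 3(b) now gives
$$
V+JT\ge f(k_1)+f(k_2)-f(\pi)+4J+1.2\,s_1s_2\ge\bar f+4J+0.16\,s_1s_2 .
$$
By (2.24),
$$
\mathcal E_J(\sigma)\ge\min E^\pi_J+4J+0.16\int s_1s_2\,d\mu. \tag{2.25}
$$

### 2.7 Conclusion

By Lemma 2, the constant $m$ in (2.22) is the value of $\mathcal E_{J_h}$ on $\mathcal G(J_h)$. Likewise, $\min E_J^\pi+4J$ in (2.25) is the value of $\mathcal E_J$ on $\mathcal G(J)$. In view of (2.1) and (2.2), we have proved (1.2) for $J\le I_\infty$ and for $J=J_h$, $h\ge1$.

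The stripes $[1,\infty]$ belong to $\mathcal G(J)$ throughout $[I_\infty,J_1]$. The stripes $[h+1,\infty]$ belong to $\mathcal G(J)$ throughout $[J_h,J_{h+1}]$. On each of these intervals, both sides of (1.2) are therefore affine in $J$. The inequality holds at the endpoints, so it holds everywhere. This proves Theorem 3. ∎

## Appendix A. Elementary estimates

### A.1 Bessel sums and proof of (2.14)

The function $B$ is decreasing. By [DLMF, §10.40(ii)],
$$
B(x)\le\bar B(x):=\sqrt{\pi x/2}\;e^{-x}\Big(1+\frac3{8x}\Big).
$$
We use the following upper bounds.

| $x$ | $\pi$ | $5\pi/3$ | $2\pi$ | $3\pi$ | $10\pi/3$ | $11\pi/3$ | $4\pi$ |
|---|---|---|---|---|---|---|---|
| $\bar B(x)\le$ | 0.10746 | 0.01636 | 0.00622 | 0.00033 | 0.00012 | 0.00005 | 0.00002 |

Tails are controlled by $\bar B(x+\pi)\le\bar B(x)/15$ for $x\ge\pi$. From $v_\pi(r)=4r^{-2}\sum_{l\ge1\text{ odd}}B(\pi lr)$ we obtain
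$$
I_\infty\le\sum_{r\ge1}r^2v_\pi(r)<0.46, \tag{A.1}
$$
$$
\sum_{r\ge2}(r+r^4)v_\pi(r)<0.13. \tag{A.2}
$$
By (2.17), the bound (A.1) gives $A(\pi)\le0.115$.

Now let $0<\omega\le\pi/3$, and put $g(\kappa)=2\sum_{y\ge1}B(\kappa y)$. By (2.3),
$$
\sum_{y\geq1}y^2v_\omega(y)=\sum_{j\in\mathbb Z}g(|\omega+2\pi j|).
$$
The terms with $j\ne0$ add up to at most
$$
\sum_{j\ge1}\big(g(2\pi j-\pi/3)+g(2\pi j)\big)<0.046 .
$$
The Fourier transform of $B(|x|)$ is $\pi(1+\xi^2)^{-3/2}$. Poisson summation therefore gives
$$
g(\omega)=-1+\sum_{l\in\mathbb Z}\frac{\pi\omega^2}{(\omega^2+4\pi^2l^2)^{3/2}}\le\frac{\pi-\omega}\omega+0.0305\,\omega^2 .
$$
Next, $\frac1\omega-\frac12\cot\frac\omega2\le0.085\,\omega$. Indeed, the ratio of the left side to $\omega$ is increasing, and it is below $0.085$ at $\pi/3$. Inserting these bounds and (2.6) in (2.17), we get
$$
t(\omega)A(\omega)\le0.085\,\omega(\pi-\omega)+0.0305\,\omega^2+0.046 .
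$$
The right side is increasing on $[0,\pi/3]$. It is below $0.266$ at $\pi/3$ and below $0.166$ at $1/2$. Since $t(\omega)\ge0.979\,\omega^2$ for $\omega\le1/2$, (2.14) follows.

### A.2 Proof of Lemma 5

All integrals are over $(0,\infty)$. We write $q=e^{-\alpha}$ and use $\int2\alpha q^n\,d\alpha=2/n^2$.

*The coefficients $a_j$.* By (2.7), $a_j\ge\int2\alpha(q^j-q^{j+1})\Pi^{-1}d\alpha$. Also $\Pi^{-1}\ge1-q^h-q^{h+1}\ge1-q^j-q^{j+1}$. Therefore
$$
a_j\ge\int2\alpha\big(q^j-q^{j+1}-q^{2j}+q^{2j+2}\big)\,d\alpha=\frac34\Big(\frac2{j^2}-\frac2{(j+1)^2}\Big),
$$
which is the stated bound. In the same way,
$$
a_1+a_2\ge\int2\alpha(q-q^4)(1-q^2-q^3)\,d\alpha>1.62\qquad(h=2),
$$
$$
a_1+a_2\ge\int2\alpha(q-q^3)(1-q^3-q^4)\,d\alpha>1.66\qquad(h\ge3).
$$

*The constant $\gamma$.* We have $(h+j)^2\le2h(h+j)$, $\sum_j\delta_j=\zeta(0)-\zeta(1)$ and $\sum_jj\delta_j=\zeta(0)$. Hence
$$
\gamma\le\frac h2\int\varrho_0\,\frac{h(\zeta(0)-\zeta(1))+\zeta(0)}{Z^2}\,d\alpha .
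$$
With $x=q^{h+1}$,
$$
\frac{\zeta(0)}{Z^2}=\frac{x(1-q^{2h})}{\Pi^2}\le\frac{x(1-x)}{(1+x)^3},
$$
$$
\frac{\zeta(0)-\zeta(1)}{Z^2}=\frac{(1-q)\,x\,(1+q^{2h-1})}{\Pi^2}\le\frac\alpha2\Big(\frac x{(1+x)^3}+\frac{qx}{(1+qx)^3}\Big).
$$
In the second line we used $1-q\le\alpha(1+q)/2$. The required integrals are
$$
\int\frac{u\,e^{-u}(1-e^{-u})}{(1+e^{-u})^3}\,du=\frac12,\qquad\int\frac{u^2e^{-u}}{(1+e^{-u})^3}\,du=\log2+\frac{\pi^2}{12}<1.516 .
$$
By (2.4), the part $\varrho_0-2\alpha$ contributes at most $\frac{h(h+1)}4\int_{2\pi}^\infty\alpha^2q^{h+1}d\alpha<10^{-6}$. Thus, for $h\ge2$,
$$
\begin{aligned}
\gamma&\le0.758\Big(\frac{h^2}{(h+1)^3}+\frac{h^2}{(h+2)^3}\Big)+\frac h{2(h+1)^2}+10^{-6}\\
&\le0.758\Big(\frac4{27}+\frac2{27}\Big)+\frac19+10^{-6}<0.28 .
\end{aligned}
$$

*The remainder for $h\ge2$.* Let $\omega\le2/(h+1)$. We use
$$
p_\alpha(\omega)=\sum_{l\in\mathbb Z}\frac{2\alpha}{\alpha^2+(\omega+2\pi l)^2}\ge\frac{2\alpha}{\alpha^2+\omega^2}
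$$
and substitute $u=(h+1)\alpha/2$. This gives
$$
R(\omega)\ge\frac{8\cos^41}{h+1}\int\frac{u^2}{1+u^2}\,\frac{du}{\cosh^4u}.
$$
Since $u\ge y:=\tanh u$, the integral is at least
$$
\int_0^1\frac{y^2(1-y^2)}{1+y^2}\,dy=\frac53-\frac\pi2 .
$$
Hence $R(\omega)\ge0.065/(h+1)\ge0.032\,\omega$.

*The case $h=1$.* By (2.4),
$$
\beta_1=\int\varrho_0\,\frac{\tanh(\alpha/2)}{4\cosh^2\alpha}\,d\alpha\le\int\frac{\alpha^2\,d\alpha}{4\cosh^2\alpha}+\int_{2\pi}^\infty\frac{\alpha^2}2e^{-2\alpha}d\alpha\le\frac{\pi^2}{48}+10^{-4}<0.206 .
$$
For $\omega\le\pi/3$ we have $\cos^2\frac\omega2\cos^2\omega\ge\frac3{16}$ and $p_\alpha(\omega)\ge\tanh\alpha$. Together with $\cosh^2\frac\alpha2\le\cosh\alpha$, these give
$$
R(\omega)\ge\frac3{16}\int\frac{2\alpha\sinh\alpha}{\cosh^4\alpha}\,d\alpha=\frac\pi{32}>0.09.\qquad∎
$$

## References

[CE] H. Cohn, N. Elkies: *New upper bounds on sphere packings I*, Ann. Math. **157**, 689 (2003).

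[CK] H. Cohn, A. Kumar: *Universally optimal distribution of points on spheres*, J. Amer. Math. Soc. **20**, 99 (2007).

[DL] M. Deza, M. Laurent: *Geometry of Cuts and Metrics*, Springer, 1997.

[DLMF] *NIST Digital Library of Mathematical Functions*, Chapter 10.

[DMW] K. De'Bell, A. B. MacIsaac, J. P. Whitehead: *Dipolar effects in magnetic thin films and quasi-two-dimensional systems*, Rev. Mod. Phys. **72**, 225 (2000).

[DR] S. Daneri, E. Runa: *Exact periodic stripes for minimizers of a local/nonlocal interaction functional in general dimension*, Arch. Ration. Mech. Anal. **231**, 519 (2019).

[FG] D. Fermi, A. Giuliani: *Periodic striped states in Ising models with dipolar interactions*, in *The Physics and Mathematics of Elliott Lieb*, EMS Press, 2022; arXiv:2203.01249.

[FILS] J. Fröhlich, R. Israel, E. H. Lieb, B. Simon: *Phase transitions and reflection positivity II*, J. Stat. Phys. **22**, 297 (1980).

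[FRA] J. S. M. Fonseca, L. G. Rizzi, N. A. Alves: *Stripe-tetragonal phase transition in the 2D Ising model with dipole interactions: partition-function zeros approach*, arXiv:1206.4501.

[GLL06] A. Giuliani, J. L. Lebowitz, E. H. Lieb: *Ising models with long-range dipolar and short-range ferromagnetic interactions*, Phys. Rev. B **74**, 064420 (2006).

[GLL07] A. Giuliani, J. L. Lebowitz, E. H. Lieb: *Striped phases in two-dimensional dipole systems*, Phys. Rev. B **76**, 184426 (2007).

[GLS] A. Giuliani, E. H. Lieb, R. Seiringer: *Formation of stripes and slabs near the ferromagnetic transition*, Commun. Math. Phys. **331**, 333 (2014).

[GR] M. Goldman, E. Runa: *On the optimality of stripes in a variational model with non-local interactions*, Calc. Var. PDE **58**, 103 (2019).

[GS] A. Giuliani, R. Seiringer: *Periodic striped ground states in Ising models with competing interactions*, Commun. Math. Phys. **347**, 983 (2016).

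[K] A. Kerschbaum: *Striped patterns for generalized antiferromagnetic functionals with power law kernels of exponent smaller than $d+2$*, arXiv:2101.02992.

[MWRD] A. B. MacIsaac, J. P. Whitehead, M. C. Robinson, K. De'Bell: *Striped phases in two-dimensional dipolar ferromagnets*, Phys. Rev. B **51**, 16033 (1995).

[R] D. Reggiani: *Global minimality of lamellae for isotropic Ohta–Kawasaki and Yukawa energies*, arXiv:2610.08485.

[RRT] E. Rastelli, S. Regina, A. Tassi: *Phase diagram of a square Ising model with exchange and dipole interactions: Monte Carlo simulations*, Phys. Rev. B **76**, 054438 (2007).
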